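\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clai}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The volume of spheres in groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a locally compact group with polynomial growth of degree $d$, the sphere of radius $n$ of a word metric has volume $n^{d-1+o(1)}$. For finitely generated groups and vertex-transitive graphs, the factor $n^{o(1)}$ is at most $\exp(C(\log\log n)^\kappa)$. For virtually nilpotent groups of step at most $3$ it is bounded, so that all balls are isoperimetric up to a constant. The best previous bound in step $s\geq 3$ was $n^{d-1/s}$. Finally, we show that a graph quasi-isometric to $\Z^d$ can have spheres of volume $n^{d-\eps}$.
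\end{abstract}
\maketitle

\section{Introduction}

\subsection{Balls, spheres and the isoperimetric profile}
Let $G$ be a noncompact, compactly generated, locally compact group with polynomial growth of degree $d$. Let $\mu$ be a Haar measure and $K$ a compact symmetric generating neighborhood of the identity. Then $G$ is unimodular and $\mu(K^n)\approx n^d$ \cite{Gu,Br}. The sphere of radius $n$ is
$$S(n)=K^n\smallsetminus K^{n-1}.$$

The isoperimetric profile of $G$ is $I(t)\approx t^{(d-1)/d}$ \cite{CS}. Tessera \cite{T1} calls a space \textbf{strongly-(IB)} if all its balls realize the profile up to constants. For $G$, this means that
\begin{equation}\label{conj}
\mu(S(n))\leq Cn^{d-1}.
\end{equation}
He asked whether (\ref{conj}) always holds. He also showed that it is not a quasi-isometry invariant, by constructing a graph quasi-isometric to $\Z^2$ with spheres of volume $\approx n^{\log 3/\log 2}$ or more \cite[Section 3.3]{T1}.

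\subsection{Known upper bounds}
In a doubling geodesic space, the volume of a sphere is at most $Cn^{-\delta}$ times that of the ball, for some $\delta>0$ depending on the doubling constant \cite{CM,T2}. To our knowledge, nothing better was known for a general $G$.

For finitely generated nilpotent groups, better bounds have come from error terms in Pansu's asymptotics $|K^n|\sim cn^d$ \cite{Pa}. Stoll \cite{St} obtained (\ref{conj}) in step $2$. In step $s\geq3$, Breuillard and Le Donne \cite{BL} obtained the exponent $d-2/(3s)$, and Gianella \cite{Gi} improved it to $d-1/s$. Bodart \cite{Bo} extended these bounds to virtually nilpotent groups. The bound (\ref{conj}) for nilpotent groups is part of a conjecture of \cite{BL}; see \cite[Section 1.2.4]{MK} for a recent account and for its role in percolation. This approach cannot work for all locally compact groups, since $\mu(K^n)/n^d$ may converge arbitrarily slowly \cite{Br}.

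\subsection{Contents of the article}
Our first result determines the growth exponent of spheres.

\begin{thm}\label{A}
For all $G$ and $K$ as above and every $\eps>0$, there are $c,C_\eps>0$ such that
$$cn^{d-1}\leq\mu(S(n))\leq C_\eps n^{d-1+\eps}\qquad\forall n\geq2.$$
\end{thm}

The lower bound is well known. For discrete groups the upper bound can be made quantitative.

\begin{thm}\label{B}
Suppose that $G$ is finitely generated, or is a simply connected nilpotent Lie group. There are constants $C$ and $\kappa$ such that
$$\mu(S(n))\leq n^{d-1}\exp\big(C(\log\log n)^\kappa\big)\qquad\forall n\geq 20.$$
The same holds in every connected, locally finite, vertex-transitive graph with polynomial growth of degree $d$.
\end{thm}

In step $3$ we remove the extra factor.

\begin{thm}\label{C}
Let $G$ be as in Theorem \ref{B}, and suppose that it has a nilpotent subgroup of finite index and of step at most $3$. Then (\ref{conj}) holds for every $K$, that is, $G$ is strongly-(IB).
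\end{thm}

We do not prove (\ref{conj}) in general: it remains open in step $4$ and beyond, and for general locally compact groups. Nor do we improve the error term for balls.

Our last result replaces the exponent $\log3/\log2$ of \cite{T1} by the optimal one. By \cite{CM,T2}, no single graph can satisfy it for all $\eps>0$.

\begin{thm}\label{D}
For every $d\geq2$ and $\eps>0$, there is a graph of bounded degree, quasi-isometric to $\Z^d$, with a vertex $o$ such that $|S(o,n)|\geq n^{d-\eps}$ for infinitely many $n$.
\end{thm}

Section \ref{s2} sets up the tools. Section \ref{s3} contains the main argument. Given a point $g$ of the sphere, we split the scales between $1$ and $n$ into very few ranges. On each range, apart from some short ones, a fixed one-parameter subgroup leads from $g$ deep into the ball. Points with the same ranges and the same subgroups form a set with many disjoint right translates, and this set must therefore be small. Theorems \ref{A} and \ref{B} are deduced in Section \ref{s4}. In Section \ref{s5} we combine this estimate with dilations to prove Theorem \ref{C}. Theorem \ref{D} is proved in Section \ref{s6}.

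Several ideas are borrowed. Cutting a geodesic and correcting its endpoint layer by layer is a technique from the regularity theory of sub-Riemannian geodesics \cite{LM,HL1}. The closest work is that of Hakavuori and Le Donne \cite{HL2}, where a geodesic either stays near a hyperplane or allows cheap corrections. Lemma \ref{frac} plays the role of Burago's splitting lemma \cite{Bu}, and Lemma \ref{shadow} is an approximation in the style of \cite{Pa,BL}. The relevance of abnormal curves to volume growth was pointed out in \cite{BL}, and Lemma \ref{sard} uses a Sard argument of the kind found in \cite{LMOPV}. Section \ref{s6} follows the idea of \cite{T1} with a different tree.

\section{Nilpotent groups at large scale: a general setting}\label{s2}

\subsection{Estimates at a given scale}
Let $N$ be a simply connected nilpotent Lie group of step at most $s$. We identify it with its Lie algebra by the exponential map. Thus $e=0$, $x^{-1}=-x$, $xyx^{-1}=\Ad(x)y$, and Lebesgue measure $\vol$ is invariant under left and right translations.

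Choose subspaces $V_1,\dots,V_s$, called layers, such that $V_j\oplus\dots\oplus V_s$ is the $j$-th term of the lower central series. Fix a Euclidean norm $|\cdot|$ for which they are orthogonal. Let $\pi_j$ be the projection onto $V_j$; the map $\pi=\pi_1$ is a homomorphism. Let $\delta_t$ multiply $V_j$ by $t^j$. Put $k=\dim V_1$, $d=\sum_j j\dim V_j$, and
$$\|x\|=\max_j|\pi_jx|^{1/j},\qquad |x|_L=|\delta_{1/L}x|,\qquad D_r=\{x:\|x\|\leq r\}.$$
Then $\vol(D_r)=r^d\vol(D_1)$. By the Campbell--Hausdorff formula, $\delta_{1/L}(\delta_Lx\cdot\delta_Ly)$ is a polynomial in $x$, $y$ and $1/L$. Its value at $1/L=0$ is the graded product $x*y$.

\begin{lem}\label{calc}
Given $m$ and $A$, there is $C$ such that for all $L\geq1$ and all $a_i,b_i\in D_{AL}$:
\begin{itemize}
\item[(i)] $\|a_1\cdots a_m\|\leq CL$;
\item[(ii)] $|a_1\cdots a_m-b_1\cdots b_m|_L\leq C\max_i|a_i-b_i|_L$;
\item[(iii)] $|a_1\cdots a_m-a_1*\dots*a_m|_L\leq C/L$;
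\item[(iv)] $\|a_1^{-1}b_1\|\leq CL\,|a_1-b_1|_L^{1/s}$.
\end{itemize}
Assertions (i) and (ii) also hold for $*$.
\end{lem}
\begin{proof}
After applying $\delta_{1/L}$, assertions (i)--(iii) say that a polynomial is bounded and Lipschitz on a compact set. For (iv), apply (ii) to $a_1^{-1}b_1$ and $a_1^{-1}a_1$.
\end{proof}

In particular $\|xy\|\leq C(\|x\|+\|y\|+1)$. By (ii), $D_{Ar}$ is covered by $C(A)$ right translates of $D_r$ when $r\geq1$. Hence, for finite $E\subset N$,
\begin{equation}\label{doub}
\vol(ED_{Ar})\leq C(A)\vol(ED_r).
\end{equation}

\subsection{Surgery on rough geodesics}
Let $H$ be a closed cocompact subgroup of $N$, with a left-invariant pseudo-metric $\rho$.

\begin{defn}
Fix $C_0\geq1$. A \textbf{rough geodesic} is a sequence $x_0,\dots,x_m$ in $H$ with $|\rho(x_i,x_j)-|i-j||\leq C_0$ for all $i,j$. We say that $\rho$ is \textbf{admissible} if, for some $C_0$, any two points are the ends of a rough geodesic, and
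$$C_0^{-1}\|x\|-C_0\leq\rho(e,x)\leq C_0\|x\|+C_0\qquad\forall x\in H.$$
\end{defn}

From now on $\rho$ is admissible. The letters $C,c$ denote positive constants depending only on these data and on the parameter $A$ when there is one. The word ``bounded'' and the symbol $O(\cdot)$ refer to such constants. Along a rough geodesic, $\|x_i^{-1}x_j\|\leq C|i-j|$.

\begin{lem}\label{surg}
Let $x_0,\dots,x_m$ be a rough geodesic, let $0\leq i_1\leq j_1\leq i_2\leq\dots\leq j_b\leq m$, and let $y_1,\dots,y_b\in H$. Then $h=(x_{i_1}y_1x_{j_1}^{-1})\cdots(x_{i_b}y_bx_{j_b}^{-1})\,x_m$ satisfies
$$\rho(x_0,h)\leq m-\sum_l(j_l-i_l)+\sum_l\rho(e,y_l)+(b+1)C_0.$$
\end{lem}
\begin{proof}
Write $x_0^{-1}h=(x_0^{-1}x_{i_1})\,y_1\,(x_{j_1}^{-1}x_{i_2})\cdots y_b\,(x_{j_b}^{-1}x_m)$.
\end{proof}

\begin{lem}\label{frac}
Let $v_0,\dots,v_{m-1}\in\R^b$ and $\theta\in[0,1]$. There is a union $\mathcal A\subset\{0,\dots,m-1\}$ of at most $b+1$ intervals such that $||\mathcal A|-\theta m|\leq2b+2$ and such that
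$$\sum_{i\in\mathcal A}v_i-\theta\sum_{i<m}v_i$$
is a sum of at most $2b+2$ terms $\alpha v_i$ with $|\alpha|\leq1$.
\end{lem}
\begin{proof}
Stromquist and Woodall \cite{SW} proved the following: given $b+1$ nonatomic probability measures on a segment, some union of at most $b+1$ intervals has measure $\theta$ for each of them. Apply this on $[0,m]$, after normalization, to Lebesgue measure and to the $b$ measures whose densities are a large constant plus a coordinate of $v_{\lfloor\tau\rfloor}$. Then round down the endpoints of the intervals.
\end{proof}

\subsection{Paths close to a subspace}
Let $F=F_1\oplus\dots\oplus F_s$ be the free nilpotent Lie group of step $s$ on $F_1=V_1$, with norms on its layers that are invariant under the orthogonal group of $V_1$. We use the notations $\pi_j$, $\delta_t$ and $\|\cdot\|$ in $F$ too. The identity of $V_1$ extends to a linear homomorphism $\iota:F\to(N,*)$ that respects the layers.

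For a subspace $W\subset V_1$, let $F^W=\bigoplus F_j^W$ be the subgroup generated by $W$. Subspaces of equal dimension are conjugate under the orthogonal group, so all estimates in $F^W$ are uniform in $W$.

\begin{lem}\label{shadow}
Let $x_0=e,\dots,x_m$ be a rough geodesic, with $m\leq L$. Let $1\leq\eta\leq L$, and suppose that all the $\pi x_i$ lie within $\eta$ of $W$. Let $q_i$ be the orthogonal projection of $\pi x_i$ on $W$. Then for each $i$ there is $\xi_i\in F^W$ with
$$\pi\xi_i=q_i,\qquad\|\xi_i\|\leq Ci,\qquad|x_i-\iota\xi_i|_L\leq C\sqrt{\eta/L}.$$
\end{lem}
\begin{proof}
Choose $0=i_0<\dots<i_b=i$ with gaps at most $2\sqrt{\eta L}$ and $b\leq C\sqrt{L/\eta}$. Put $\sigma_l=x_{i_l}^{-1}x_{i_{l+1}}$ and $\tau_l=q_{i_{l+1}}-q_{i_l}$, and let $\xi_i=\tau_0\cdots\tau_{b-1}\in F^W$. By the Campbell--Hausdorff formula, this product and all its subproducts have norm at most $C\sum|\tau_l|\leq Ci$.

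We have $|\pi\sigma_l-\tau_l|\leq2\eta$ and $\|\sigma_l\|\leq C\sqrt{\eta L}$, so $|\sigma_l-\tau_l|_L\leq C\eta/L$. By Lemma \ref{calc}, $|x_{i_{l+1}}-x_{i_l}*\tau_l|_L\leq C\eta/L$. Hence the point $x_{i_l}*\iota(\tau_l\cdots\tau_{b-1})$ moves by at most $C\eta/L$ in the norm $|\cdot|_L$ when $l$ increases by $1$. It goes from $\iota\xi_i$ to $x_i$ in $b$ steps.
\end{proof}

\section{Exposed sets have codimension one}\label{s3}

\begin{defn}
A set $E\subset H$ is \textbf{$(R,A)$-exposed} if for every $g\in E$ there is $a\in H$ with $\rho(a,g)\leq R+A$ and $\rho(a,E)\geq R-A$.
\end{defn}

The property passes to subsets. Moving $a$ along a rough geodesic towards $g$ shows that $E$ is also $(R',C)$-exposed for every $R'\leq R$.

\begin{thm}\label{cover}
Let $\kappa=k(s-1)+2$ and $A\geq1$. There is $C$ such that, for all $R\geq1$, every $(R,A)$-exposed set of diameter at most $AR$ is a union of at most $\Phi(R)R^{d-1}$ sets of diameter at most $C$, where
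$$\Phi(R)=\exp\big(C(\log\log(R+20))^\kappa\big).$$
\end{thm}

\subsection{A partition of the scales}
Fix a rough geodesic $x_0=e,\dots,x_R$ with $R=2^U$ and $U\geq2$, and put $p_i=\pi x_i$. For $1\leq m\leq k+1$, define the widths
$$w_m(L)=\min_{\dim W=m-1}\ \max_{i\leq L}\ \dist(p_i,W),\qquad\alpha_m(v)=\log_2\max\{1,w_m(2^v)\}.$$
Each $\alpha_m$ is nonnegative and nondecreasing, and $\alpha_{k+1}=0$. We set $\alpha_0=+\infty$.

All intervals $J=[u,v]\subset[0,U]$ below have integer endpoints and length $\ell=v-u\geq1$. We say that $J$ lies \emph{above} a number $\theta$ if $u-4s\ell\geq\theta$, and \emph{below} $\theta$ if $v+4s\ell\leq\theta$.

\begin{defn}\label{reg}
An interval $J_0$ is \textbf{regular} if there are $m\in\{0,\dots,k\}$ and intervals $J_0\subset J_1\subset\dots\subset J_{s-1}$, with $J_j=[u_j,v_j]$, such that:
\begin{itemize}
\item[(a)] $J_{s-1}$ lies above $\alpha_{m+1}(v_{s-1})$;
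\item[(b)] $J_{j-1}$ lies below $\alpha_m(v_j)$ for $1\leq j\leq s-1$.
\end{itemize}
\end{defn}

Condition (a) says that the projected path stays very close to a subspace of dimension $m$. Condition (b) says that it spreads out in every direction of this subspace, $s-1$ times in succession.

\begin{lem}\label{part}
One can cut $[0,U]$ into at most $(C\log U)^{\kappa-1}$ intervals, each of which is regular or has length $1$.
\end{lem}
\begin{proof}
Given $\theta$, any interval can be cut into at most $C\log U$ pieces, each of which has length $1$ or lies above or below $\theta$. Indeed, repeatedly bisect the pieces that do not qualify: in each generation there are boundedly many of them. We call this cutting at $\theta$.

Say that $J$ has type $(m,j)$ if it is the first term of a chain $J_j\subset\dots\subset J_{s-1}$ satisfying (a) and those conditions in (b) that involve only this chain. An interval of type $(m,0)$ is regular. So is an interval of type $(0,s-1)$, by taking a constant chain.

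First cut $[0,U]$ at $0$. Every piece has length $1$ or type $(k,s-1)$. Next, if $J=[u,v]$ has type $(m,j)$ with $m,j\geq1$, cut it at $\alpha_m(v)$. A piece below $\alpha_m(v)$ has type $(m,j-1)$. A piece above $\alpha_m(v)$ has type $(m-1,s-1)$, because $\alpha_m$ is nondecreasing. The process stops after at most $1+k(s-1)$ rounds.
\end{proof}

\subsection{Inward directions on regular intervals}

\begin{prop}\label{core}
There are constants $\ell_*$ and $C$ with the following property. Let $[u_0,v_0]$ be regular of length $\ell_0\geq\ell_*$, and let $X=2^{-v_0}p_{2^{v_0}}$. For every real $t\in[2^{u_0},2^{v_0}]$ there is $h\in H$ with
$$\rho(x_R,h)\leq R-t+C2^{-\ell_0}t,\qquad\|(tX)^{-1}h\|\leq C2^{-\ell_0}t.$$
\end{prop}
\begin{proof}
Take $m$ and the $J_j$ from Definition \ref{reg}, and let $\ell_j$ be the length of $J_j$. Put
$$L_j=2^{v_j},\qquad L=L_{s-1},\qquad\eps=2^{u_0-\ell_0},\qquad\eta=2^{u_{s-1}-4s\ell_{s-1}}.$$
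Since the intervals are nested and $\alpha_{m+1}\geq0$, we have
\begin{equation}\label{sizes}
1\leq\eta\leq\eps\leq2^{-\ell_0}t,\qquad2^{-2\ell_j}L_j\leq\eps\quad(0\leq j\leq s-1).
\end{equation}
By (a), the points $p_0,\dots,p_L$ lie within $\eta$ of a subspace $W$ of dimension $m$. Let $q_i$ and $\xi_i$ be given by Lemma \ref{shadow}; note that $\xi_0=e$.

Call \emph{surgery} a product of boundedly many factors $\xi_{i_l}y_l\xi_{j_l}^{-1}$ with
$$i_1\geq j_1\geq i_2\geq\cdots,\qquad\sum_l(i_l-j_l)=t+O(1),\qquad y_l\in F^W,\quad\|y_l\|\leq C\eps.$$

\noindent\emph{First step: cutting.} Apply Lemma \ref{frac} to the increments of $q_0,\dots,q_{L_0}$ with $\theta=t/L_0$. This gives a surgery $h_1=\prod\xi_{i_l}\xi_{j_l}^{-1}$, with indices at most $L_0$, such that $Z=\pi h_1$ equals $\theta q_{L_0}+O(1)$. Thus $|Z-tX|\leq C\eta$.

\smallskip\noindent\emph{Second step: correcting.} For $j=1,\dots,s$, we construct a surgery $h_j$, with indices at most $L_{j-1}$, such that $h_j-Z\in F_{j+1}\oplus\dots\oplus F_s$. If $W=0$ we take $h_j=h_1$. Otherwise, suppose that $h_j$ is constructed and $j<s$.

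Put $\Lambda=2^{4s\ell_{j-1}}L_{j-1}$. By (b), $w_m(L_j)\geq\Lambda$. So for each unit vector $\lambda\in W$, some $p_i$ with $i\leq L_j$ is at distance at least $\Lambda$ from $W\cap\lambda^\perp$. Hence $|\langle q_i,\lambda\rangle|\geq\Lambda-\eta$. Now $\eta$, $|Z|$ and the $|q_{i'}|$ with $i'\leq L_{j-1}$ are all at most $CL_{j-1}$. If $\ell_*$ is large, it follows that $i>L_{j-1}$ and $|\langle q_i-Z,\lambda\rangle|\geq\Lambda/2$. Therefore the convex hull of the vectors $\pm(q_i-Z)$, with $L_{j-1}<i\leq L_j$, contains the ball of radius $\Lambda/2$ of $W$.

The error $z=\pi_{j+1}h_j$ satisfies $|z|\leq CL_{j-1}^{j+1}$. We can write $z=\sum_a[e_a,z_a]$, where $(e_a)$ is an orthonormal basis of $W$, $z_a\in F_j^W$ and $|z_a|\leq C|z|$. Applying Carath\'eodory's theorem to each $\Lambda e_a/2$, we get a sum of boundedly many terms
$$-z=\sum_l[q_{i_l}-Z,y_l],\qquad L_j\geq i_1\geq i_2\geq\dots>L_{j-1},$$
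with $y_l\in F^W_j$ and $|y_l|\leq C|z|/\Lambda$. By (\ref{sizes}), $\|y_l\|\leq C2^{-4\ell_{j-1}}L_{j-1}\leq C\eps$. Put
$$\bar y=\prod_ly_l,\qquad h_{j+1}=\Big(\prod_l\xi_{i_l}y_l\xi_{i_l}^{-1}\Big)\,h_j\,\bar y^{-1}.$$
This is a surgery, its last factor having index $0$. Modulo $F_{j+2}\oplus\dots\oplus F_s$, the layer $F_{j+1}$ is central, and
$$\xi_{i_l}y_l\xi_{i_l}^{-1}\equiv[q_{i_l},y_l]\cdot y_l,\qquad\bar yh_j\bar y^{-1}\equiv h_j-\sum_l[Z,y_l].$$
So $h_{j+1}\equiv h_j-z$, which completes the induction. In the end, $h_s=Z$.

\smallskip\noindent\emph{Third step: returning to $H$.} In the product defining $h_s$, replace each $\xi_i$ by $x_i$, and each $y_l$ by an element of $H\cap\iota(y_l)D_C$, which exists by cocompactness. Let $h\in H$ be the resulting product. Lemma \ref{surg}, applied to the reversed sequence $x_R,\dots,x_0$, gives $\rho(x_R,h)\leq R-t+C\eps$.

Every factor lies in $D_{CL}$ and differs from the image under $\iota$ of the one it replaces by at most $C\sqrt{\eta/L}$ in the norm $|\cdot|_L$. By Lemma \ref{calc}(ii) and (iii), $|h-Z|_L\leq C\sqrt{\eta/L}$. The same bound holds for $|h-tX|_L$. By (iv) and (\ref{sizes}),
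$$\|(tX)^{-1}h\|\leq CL(\eta/L)^{1/(2s)}\leq C2^{-2\ell_{s-1}}L\leq C\eps.\qedhere$$
\end{proof}

\begin{cor}\label{inward}
Let $A\geq1$. There are a finite set $\Sigma\subset V_1$ and constants $\ell_*,c$ with the following property. Suppose that $E\subset H$ and $g\in E$ satisfy $\rho(gx_R,E)\geq R-A$. Then for every regular interval $[u,v]$ of length $\ell\geq\ell_*$, there is $X\in\Sigma$ such that
\begin{equation}\label{cone}
\|(tX)^{-1}g^{-1}g'\|\geq ct\qquad\forall g'\in E,\quad\forall t\in[2^u,2^v].
\end{equation}
\end{cor}
\begin{proof}
The vectors $p_i/i$ lie in a fixed ball. Let $\Sigma$ be a finite $\zeta$-net of that ball, and replace the vector $X$ of Proposition \ref{core} by a nearest point of $\Sigma$. Since $2^{-\ell}t\geq1$, Lemma \ref{calc} gives $\|(tX)^{-1}h\|\leq C(2^{-\ell}+\zeta^{1/s})t$. For $x=g^{-1}g'$ we get
$$R-A\leq\rho(x_R,h)+\rho(h,x)\leq R-t+C(2^{-\ell}+\zeta^{1/s})t+C\|(tX)^{-1}x\|.$$
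It suffices to take $\zeta$ small and $\ell_*$ large.
\end{proof}

\subsection{Counting by translations}

\begin{lem}\label{count}
Let $E\subset N$ be finite and $X\in\Sigma$. If (\ref{cone}) holds for all $g\in E$, then
$$2^{-u}\vol(ED_{2^u})\leq C\,2^{-v}\vol(ED_{2^v}).$$
\end{lem}
\begin{proof}
Put $r=2^u$, and let $r\leq t\leq2^v$. Suppose that $gy(tX)=g'y'$ with $g,g'\in E$ and $y,y'\in D_r$. Then
$$(tX)^{-1}g^{-1}g'=(tX)^{-1}y(tX)y'^{-1}.$$
Comparing with the case $y=y'=e$ by Lemma \ref{calc}(ii), we see that this element has norm at most $Ct(r/t)^{1/s}$. This contradicts (\ref{cone}) if $t\geq Br$, for a large constant $B$.

So the right translates $ED_r\cdot(iBrX)$, for integers $0\leq i\leq2^v/(Br)$, are disjoint. They have equal volume, there are at least $2^v/(Br)$ of them, and they lie in $ED_{C2^v}$. We conclude by (\ref{doub}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
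We may assume that $R$ is large. Replace $R$ by a power of two $2^U\in(R/4,R/2]$ and enlarge $A$. Then for each $g\in E$ there is a rough geodesic $x_0=e,\dots,x_R$ with $\rho(gx_R,E)\geq R-A$.

Let $E'\subset E$ be maximal such that the sets $gD_1$, $g\in E'$, are disjoint. Since $E\subset E'D_1D_1$, it suffices to bound $|E'|$. Put $Q=(C\log U)^{\kappa-1}$. To each $g\in E'$, attach the partition given by Lemma \ref{part} and, for each of its intervals of length at least $\ell_*\geq 2$, a vector given by Corollary \ref{inward}. These data take at most $\exp(CQ\log U)$ values.

Let $E''$ be a set of points with the same data, and put $f(u)=2^{-u}\vol(E''D_{2^u})$. For each interval $[u,v]$ of the partition we have $f(u)\leq Cf(v)$. This is Lemma \ref{count} if $v-u\geq\ell_*$, and it is trivial otherwise. Hence
$$|E''|\vol(D_1)=f(0)\leq C^Qf(U)\leq C^{Q+1}R^{d-1}.$$
Summing over the data, $|E'|\leq\exp(C(\log U)^\kappa)R^{d-1}$.
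\end{proof}

\section{Spheres in groups of polynomial growth}\label{s4}

\subsection{Finitely generated groups and transitive graphs}\label{s41}
\begin{proof}[Proof of Theorem \ref{B}]
If $G$ is a simply connected nilpotent Lie group, take $H=N=G$. If $G$ is finitely generated, it has a torsion-free nilpotent subgroup $H$ of finite index \cite{Gr}, and $H$ is a lattice in its Malcev completion $N$. In both cases let $\rho$ be the restriction to $H$ of the word metric of $G$.

For a transitive graph we use Trofimov's theorem \cite{Tr}. The vertices have an automorphism-invariant partition into finite blocks, such that the group induced on the blocks is finitely generated and virtually nilpotent, with finite stabilizers. Let $H$ be a torsion-free nilpotent subgroup of finite index in this group. Let $B$ be the block of the base point, and let $\rho(h,h')$ be the Hausdorff distance between $hB$ and $h'B$.

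In all cases, $(H,\rho)$ is isometric to the original space up to a bounded additive error, so it has rough geodesics. It is quasi-isometric to $N$ through the inclusion, and Guivarc'h's estimate \cite{Gu} shows that $\rho$ is admissible, with the same $d$. For a suitable constant $A$, the sphere $S(n)$ lies in a bounded neighborhood of
\begin{equation}\label{En}
E_n=\{g\in H:|\rho(e,g)-n|\leq A\}.
\end{equation}
This set is $(n,A)$-exposed, with $a=e$. Theorem \ref{cover} applies, and sets of bounded diameter have bounded measure.
\end{proof}

\subsection{Locally compact groups}
\begin{proof}[Proof of Theorem \ref{A}]
For the lower bound, take $g=g_1\cdots g_{2n+1}\in S(2n+1)$ with $g_i\in K$. Then $K^ng$ and $K^n$ are disjoint. By right invariance of $\mu$,
$$\mu(K^n)\leq\sum_i\mu(K^ng_i\smallsetminus K^n)\leq(2n+1)\mu(S(n+1)).$$

For the upper bound, let $\rho$ be the word metric of $G$. By Breuillard \cite[Theorem 1.1 and Corollary 1.9]{Br}, the spaces $(G,\rho/r,e)$ converge as $r\to\infty$, in the pointed Gromov--Hausdorff sense, to a graded nilpotent Lie group $N$ of homogeneous dimension $d$ with a left-invariant sub-Finsler metric $d_\infty$. This metric is geodesic and homogeneous, hence admissible on $H=N$.

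Fix a large $M$. There is $r_0\geq1$ such that, for $r\geq r_0$, every ball of radius $3M$ in $(G,\rho/r)$ admits a map to $(N,d_\infty)$ that changes distances by at most $1$.

Let $Mr_0\leq R\leq n$, and let $E\subset S(n)$ have diameter at most $2R$. For each $g\in E$, a geodesic from $e$ to $g$ contains a point $a$ with $\rho(a,g)=\rho(a,E)=\lfloor R\rfloor$. Map $E$ and these points to $N$, using $r=R/M$. The image of $E$ is $(M,3)$-exposed and has diameter at most $3M$. By Theorem \ref{cover}, $E$ is a union of at most $\Phi(M)M^{d-1}$ sets of diameter at most $2R/\Lambda$, where $\Lambda=2M/(C+1)$ and $C$ does not depend on $M$.

Choose $M$ so that $\Lambda\geq2$ and $\Phi(M)M^{d-1}\leq\Lambda^{d-1+\eps}$. Start from $E=S(n)$ and $R=n$, and repeat this subdivision until $R<Mr_0$. We obtain a cover of $S(n)$ by at most $(\Lambda n)^{d-1+\eps}$ sets of diameter at most $2Mr_0$.
\end{proof}

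\section{Groups of step at most three are strongly-(IB)}\label{s5}

In this section $s=3$, and $V_2$ or $V_3$ may be zero. By Section \ref{s41}, Theorem \ref{C} follows from the next statement.

\begin{thm}\label{three}
The set $E_n$ defined in (\ref{En}) is a union of at most $Cn^{d-1}$ sets of diameter at most $C$.
\end{thm}

We will show that dilations move the points of $E_n$ inwards, at all scales above a threshold that is large only near an algebraic hypersurface. Below this threshold we use Theorem \ref{cover}.

We may assume that $n$ is large. Enlarging $C_0$, we may also assume that each $g\in E_n$ ends a rough geodesic $x_0=e,\dots,x_n=g$. The Campbell--Hausdorff formula gives $xy=x*y+\frac12\pi_3[\pi x,\pi y]$. So for $0<\lambda\leq1$,
\begin{equation}\label{dil}
\delta_\lambda(xy)=\delta_\lambda(x)\,\delta_\lambda(y)\,z,\qquad z\in V_3,\quad|z|\leq C(1-\lambda)|\pi x|\,|\pi y|.
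\end{equation}

\subsection{Dilating a geodesic}

\begin{lem}\label{dilate}
Let $g\in E_n$ and $1\leq t\leq n/2$. Then $\delta_{1-t/n}(g)=hzy$, where $h\in H$, $z\in V_3$, $y\in N$ and
$$\rho(e,h)\leq n-t+C\sqrt t,\qquad|h-g|_n\leq Ct/n,\qquad|z|\leq Ct^{3/2}n,\qquad\|y\|\leq Ct^{3/4}.$$
\end{lem}
\begin{proof}
Put $\theta=t/n$ and $\delta=\delta_{1-\theta}$. In this proof, error terms $O(\cdot)$ in $N$ are measured with $|\cdot|_n$. We have $|[a,b]|_n\leq C|a|_n|b|_n$, and the operators $\Ad(x_i)$ are bounded for this norm.

A product $a_1\cdots a_m$ equals $\sum a_i$ plus a combination of double and triple brackets, whose coefficients are bounded independently of $m$. Hence, if $\Theta=\sum(|a_i|_n+|b_i|_n)$ is bounded,
\begin{equation}\label{lin}
a_1\cdots a_m-b_1\cdots b_m=\sum(a_i-b_i)+O\Big(\Theta\sum|a_i-b_i|_n\Big),
\end{equation}
uniformly in $m$.

\smallskip\noindent\emph{First step: the dilation as a product.} Put $\sigma_i=x_i^{-1}x_{i+1}$ and $\omega_i=x_{i+1}x_i^{-1}=\Ad(x_i)\sigma_i=O(1/n)$. By telescoping,
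$$\delta(g)g^{-1}=\nu_0\cdots\nu_{n-1},\qquad\nu_i=\Ad(x_i)\big(\delta(x_i)^{-1}\delta(x_i\sigma_i)\sigma_i^{-1}\big).$$
Since $\sigma_i$ is bounded, $\delta(\sigma_i)\sigma_i^{-1}=-\theta\sigma_i+O(\theta/n^2)$. Together with (\ref{dil}), this gives $\nu_i=-\theta\omega_i+O(\theta/n^2)$.

\smallskip\noindent\emph{Second step: deleting steps.} Cut $\{0,\dots,n-1\}$ into $M=\lceil\sqrt t\rceil$ intervals $I$ of length at most $2n/M$. In each one, Lemma \ref{frac} gives a union $\mathcal A_I$ of boundedly many intervals with
$$|\mathcal A_I|=\theta|I|+O(1),\qquad\sum_{\mathcal A_I}\omega_i=\theta\sum_I\omega_i+\epsilon_I.$$
Here $\epsilon_I$ is a sum of boundedly many terms $\alpha\omega_i$ with $|\alpha|\leq1$. By (\ref{lin}), with $b_i=e$ and $\Theta=O(\sqrt t/n)$,
$$\prod_I\nu_i=-\theta\sum_I\omega_i+O(t/n^2),\qquad\prod_{\mathcal A_I}\omega_i^{-1}=-\theta\sum_I\omega_i-\epsilon_I+O(t/n^2).$$
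All products are taken in increasing order of indices. Let $\mathcal A=\bigcup\mathcal A_I$ and $\epsilon=\sum\epsilon_I$. Multiplying the $M$ blocks and using (\ref{lin}) with $\Theta=O(\theta)$, we get
\begin{equation}\label{del}
\prod_{\mathcal A}\omega_i^{-1}=\delta(g)g^{-1}-\epsilon+O(t^{3/2}/n^2).
\end{equation}

\noindent\emph{Third step: the rounding error.} The vector $\epsilon$ is a sum of $O(M)$ terms $\alpha\Ad(x_i)\sigma$, with $0\leq\alpha\leq1$ and $\sigma\in H$ bounded. The increments of $j\mapsto\Ad(x_j)\sigma$ are $O(1/n^2)$. Apply Lemma \ref{frac} to these increments for $i\leq j<n$, with the fraction $\alpha$. It shows that $\alpha\Ad(x_i)\sigma-\alpha\Ad(g)\sigma$ is, up to $O(1/n^2)$, a sum of boundedly many terms $\Ad(x_j)\sigma^{\pm1}$. Therefore
$$\epsilon=gy_0g^{-1}+\sum_lx_{j_l}y_lx_{j_l}^{-1}+O(M/n^2),$$
where $|y_0|\leq CM$, the sum has $O(M)$ terms, and each $y_l$ with $l\geq1$ is a bounded element of $H$.

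Insert each factor $x_{j_l}y_lx_{j_l}^{-1}$ into the product (\ref{del}), after the indices $i<j_l$ and before the others. Call the result $\Pi$, and put $h=\Pi g$. Since $\omega_i^{-1}\cdots\omega_{j-1}^{-1}=x_ix_j^{-1}$, Lemma \ref{surg} applies with $b=O(M)$. It gives $\rho(e,h)\leq n-t+CM$. Also $\Pi=O(\theta)$, so $|h-g|_n\leq C\theta$.

By (\ref{lin}) and (\ref{del}),
$$\Pi\cdot gy_0g^{-1}=\delta(g)g^{-1}+O(t^{3/2}/n^2).$$
So $x=(hy_0)^{-1}\delta(g)$ is $O(t^{3/2}/n^2)$, by Lemma \ref{calc}. That is, $|\pi_1x|\leq C\sqrt t$, $|\pi_2x|\leq Ct^{3/2}$ and $|\pi_3x|\leq Ct^{3/2}n$. Take $z=\pi_3x$, which is central, and $y=y_0\cdot(x-z)$.
\end{proof}

\subsection{Correcting the third layer}
Fix $w_1,\dots,w_b\in H\cap(V_2\oplus V_3)$ whose components in $V_2$ span $V_2$. Commutators of elements of $H$ provide such a family.

Let $x_0=e,\dots,x_m=h$ be a rough geodesic with $m\leq2n$, and put $p_i=\pi x_i$. Let $\eta$ be the largest number in $[0,1]$ such that the convex hull of the vectors $\pm[p_i,w_l]$ contains the closed ball of radius $\eta n$ of $V_3$.

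\begin{lem}\label{vert}
Let $\beta\geq1$ be an integer, and let $z\in V_3$ with $|z|\leq\beta\eta n$. There is $h'\in H$ with
$$\rho(e,h')\leq\rho(e,h)+C\sqrt\beta,\qquad\|(hz)^{-1}h'\|\leq C\beta^{1/3}.$$
\end{lem}
\begin{proof}
By Carath\'eodory's theorem, $z$ is a sum of boundedly many terms $\alpha[p_i,w]$, with $0\leq\alpha\leq1$ and $w=w_l^{\pm\beta}$. Note that $\rho(e,w)\leq C\sqrt\beta$. By Lemma \ref{frac}, $\alpha p_i$ is, up to $O(1)$, a sum of boundedly many differences $p_j-p_{j'}$.

The subgroup $V_2\oplus V_3$ is abelian, and $x_jwx_j^{-1}=w+[p_j,w]$. So the product of all the corresponding factors $x_jwx_j^{-1}$ and $x_{j'}w^{-1}x_{j'}^{-1}$, in any order, is an element $z'\in V_3$ with $|z'-z|\leq C\beta$. Take $h'=z'h$ and apply Lemma \ref{surg}.
\end{proof}

\begin{lem}\label{sard}
There are $\gamma>0$ and a nonzero polynomial $P$ on $N$, homogeneous with respect to the dilations $\delta_t$, such that for every rough geodesic as above,
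$$|P(\delta_{1/n}h)|\leq C(\eta+1/n)^\gamma.$$
\end{lem}
\begin{proof}
If $V_3=0$, then $\eta=1$ and we take $P=1$. Otherwise, for a unit vector $\lambda\in V_3$, define $T_\lambda:V_1\to\R^b$ by $T_\lambda X=(\langle\lambda,[X,w_l]\rangle)_l$. A linear map $B:V_1\to V_1$ extends to an endomorphism $B_*$ of $F$. Consider the polynomial map $\Psi(B,\xi)=\iota(B_*\xi)$.

The third layer of $\Psi(B,\xi)$ is a linear combination of brackets $[BX,[BX',BX'']]$, with coefficients linear in $\xi$. By the Jacobi identity, all its partial derivatives lie in the span of $[BV_1,V_2]$. If $T_\lambda B=0$, this span is orthogonal to $\lambda$. So the set
$$\mathcal Z=\{\Psi(B,\xi):T_\lambda B=0\text{ for some unit }\lambda\}$$
consists of critical values of $\Psi$. By the semialgebraic Sard theorem \cite{BCR}, some nonzero polynomial vanishes on $\mathcal Z$. As $\mathcal Z$ is invariant under dilations, so does each homogeneous component. Let $P$ be a nonzero one.

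\L ojasiewicz's inequality \cite{BCR} says that if $f_1,f_2$ are continuous semialgebraic functions on a compact semialgebraic set and $f_1$ vanishes wherever $f_2$ does, then $|f_1|\leq C|f_2|^{\gamma_0}$ for some $\gamma_0>0$. Thus, for bounded $B$ and $\xi$ and unit $\lambda$,
\begin{equation}\label{loj}
|P(\Psi(B,\xi))|\leq C|T_\lambda B|^{\gamma_0}.
\end{equation}

We may assume that $\eta'=\eta+1/n<1$. Then there is a unit $\lambda$ with $|T_\lambda p_i|\leq C\eta n$ for all $i$. Let $W$ be spanned by the singular directions of $T_\lambda$ with singular value at most $\sqrt{\eta'}$, and let $B$ be the orthogonal projection on $W$. Then $|T_\lambda B|\leq\sqrt{\eta'}$ and $\dist(p_i,W)\leq C\sqrt{\eta'}\,n$. By Lemma \ref{shadow} with $L=Cn$, the point $\delta_{1/n}h$ lies within $C\eta'^{1/4}$ of $\iota\xi=\Psi(B,\xi)$, for some bounded $\xi\in F^W$. The lemma follows from (\ref{loj}).
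\end{proof}

\subsection{Counting by dilations}
Put $\zeta(x)=|P(\delta_{1/n}x)|$. We normalize $P$ so that $\zeta\leq1$ on $E_n$ for all $n$.

\begin{clai}\label{dilin}
There are constants $B,c$ such that, for $n$ large and $g,g'\in E_n$,
$$\|\delta_{1-t/n}(g)^{-1}g'\|\geq ct\qquad\text{whenever}\quad B\min\{\zeta(g)^{-B},n^{2/3}\}\leq t\leq n/2.$$
\end{clai}
\begin{proof}
Let $B\geq\max\{4,2/\gamma\}$. The constants $C$ in this proof do not depend on $B$. It suffices to find $h'\in H$ with
$$\rho(e,h')\leq n-t+CB^{-1/4}t,\qquad\|\delta_{1-t/n}(g)^{-1}h'\|\leq CB^{-1/4}t.$$
Indeed, we then have $\rho(h',g')\geq t-A-CB^{-1/4}t$ and $t\geq B$, and the claim follows for $B$ large.

Take $h,z,y$ from Lemma \ref{dilate}, and note that $t^{3/4}\leq B^{-1/4}t$. If $t\geq Bn^{2/3}$, then $\|z\|\leq Ct^{1/2}n^{1/3}\leq CB^{-1/2}t$, and $h'=h$ works.

Otherwise, $\zeta=\zeta(g)$ satisfies $B\zeta^{-B}\leq t<Bn^{2/3}$. Hence $\zeta\geq n^{-1/4}$ and $\zeta^{1/\gamma}\geq n^{-1/2}$. Since $|h-g|_n\leq CBn^{-1/3}$, we have $\zeta(h)\geq\zeta/2$ for $n$ large. By Lemma \ref{sard}, a rough geodesic from $e$ to $h$ has $\eta\geq c\zeta^{1/\gamma}$. So Lemma \ref{vert} applies to $z$ with $\beta=\lceil Ct^{3/2}\zeta^{-1/\gamma}\rceil$. It provides $h'$, because
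$$\sqrt\beta\leq Ct^{3/4}\zeta^{-B/4}\leq CB^{-1/4}t.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Let $E'\subset E_n$ be maximal such that the sets $gD_1$ are disjoint. We must show that $|E'|\leq Cn^{d-1}$. Put $j_0=\lceil\log_2n\rceil$. For $0\leq j<j_0$, let $E^j$ be the set of $g\in E'$ with $2^{-j-1}<\zeta(g)\leq2^{-j}$. Let $E^{j_0}$ be the rest of $E'$.

Fix $j$, and put
$$r=B\min\{2^{B(j+1)},n^{2/3}\},\qquad\Omega=E^jD_r.$$
Claim \ref{dilin} applies to all $g\in E^j$ for $r\leq t\leq n/2$. Let $\lambda=1-t/n$ with $t$ in this range. If $\delta_\lambda(gy)=g'y'$ with $g,g'\in E^j$ and $y,y'\in D_r$, then (\ref{dil}) gives
$$\|\delta_\lambda(g)^{-1}g'\|\leq C\big(r+(tr)^{1/3}\big).$$
This contradicts the claim when $t\geq B'r$, for a large constant $B'$. Hence the sets $\delta_\lambda\Omega$, for $\lambda=(1-B'r/n)^i\in[1/2,1]$, are disjoint. There are at least $cn/r$ of them, and each has volume at least $2^{-d}\vol(\Omega)$.

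On $\Omega$ we have $\zeta\leq2^{-j}+Cr/n\leq C2^{-j/3}$. By homogeneity of $P$, the same holds on all these sets, and they lie in $D_{Cn}$. On a bounded set, the region where a fixed nonzero polynomial is at most $\tau$ in absolute value has volume at most a constant times a positive power of $\tau$. Thus, for some $\gamma'>0$,
$$\vol(\Omega)\leq C2^{-\gamma'j}\,r\,n^{d-1}.$$

Taking a maximal disjoint family of sets $gD_r$ with $g\in E^j$, we see that $E^j$ is a union of at most $C2^{-\gamma'j}(n/r)^{d-1}$ sets of diameter at most $Cr$. Each of them is $(r,C)$-exposed, so by Theorem \ref{cover} it has at most $C\Phi(r)r^{d-1}$ points. Since $\log r\leq C(j+1)$, we obtain
$$|E'|\leq Cn^{d-1}\sum_{j\geq0}2^{-\gamma'j}\exp\big(C(\log(j+3))^\kappa\big),$$
and the series converges.
\end{proof}

\section{Instability under quasi-isometry: the optimal exponent}\label{s6}

\begin{proof}[Proof of Theorem \ref{D}]
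Let $0<\alpha\leq1$. Define $m_1=1$, $\sigma_i=m_1+\dots+m_i$ and $m_{i+1}=\lceil(1+\alpha)\sigma_i\rceil$. Then $\sigma_{i+1}\geq2\sigma_i$ and $\sigma_i\leq C(2+\alpha)^i$.

For $q\geq1$, consider the $2^{dq}$ lattice paths that start at $4\sigma_qe_d$ and make the successive straight moves
$$\pm m_qe_1,\dots,\pm m_qe_d,\ \pm m_{q-1}e_1,\dots,\pm m_{q-1}e_d,\ \dots,\ \pm m_1e_1,\dots,\pm m_1e_d.$$
Identifying common initial segments gives a tree $T_q$. Attach all the $T_q$ to the ray $\N e_d$. We obtain a tree $T$ with a natural map to $\Z^d$. Here $|\cdot|$ denotes the $\ell^1$ norm.

\begin{clai}
There is an integer $\Lambda$ such that $d_T(x,y)\leq\Lambda|x-y|$ for all $x,y\in T$. In particular, $T$ embeds in $\Z^d$.
\end{clai}
\begin{proof}
Suppose that a move $\pm m_ie_j$ starts at $z$, and that $y$ lies on this move or after it. The later moves parallel to $e_j$ have total length at most $m_i/(1+\alpha)$, and $d_T(z,y)\leq2dm_i$. So $y_j-z_j$ has the sign of the move, and
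\begin{equation}\label{arm}
d_T(z,y)\leq\Lambda_0|y_j-z_j|,\qquad\Lambda_0=2d(1+\alpha)/\alpha.
\end{equation}
The claim is trivial when $x$ and $y$ lie on a single move or both lie on the ray. Up to exchanging $x$ and $y$, three cases remain.

If the path from $x$ to $y$ passes through two opposite moves with the same starting point, add the two corresponding inequalities (\ref{arm}).

Suppose that $x$ lies on the ray, or on a move preceding that of $y$. Let $z$ be the first turning point of the path from $x$ to $y$, and let $e_j$ be the next direction. Then $x_j=z_j$, so $d_T(z,y)\leq\Lambda_0|x-y|$. Also $d_T(x,z)=|x-z|\leq|x-y|+d_T(z,y)$.

Finally, if $x\in T_p$ and $y\in T_q$ with $p<q$, then $y_d-x_d\geq3\sigma_q-5\sigma_p\geq\sigma_q/2$, while $d_T(x,y)\leq(4+2d)\sigma_q$.
\end{proof}

Replace every edge of $\Z^d$ that is not in $T$ by a path of length $\Lambda$. The resulting graph has bounded degree and is quasi-isometric to $\Z^d$. A path between $x,y\in T$ that uses no edge of $T$ has length at least $\Lambda|x-y|\geq d_T(x,y)$. So $T$ is isometrically embedded.

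The $2^{dq}$ leaves of $T_q$ therefore lie on the sphere of radius $n_q=(4+d)\sigma_q$ about the origin, and
$$2^{dq}\geq c\,n_q^{\,d\log2/\log(2+\alpha)}.$$
For $\alpha$ small and $q$ large, this exceeds $n_q^{d-\eps}$.
\end{proof}

\end{document}
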